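\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathrm{e}}
\newcommand{\I}{\mathrm{i}}
\newcommand{\id}{\mathbf{1}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\Op}{\mathrm{Op}}
\newcommand{\Or}{\mathcal{O}}
\newcommand{\Ot}{\tilde{\mathcal{O}}}
\newcommand{\fock}{\mathscr{F}}
\newcommand{\Hf}{H_{\mathrm f}}
\newcommand{\Hloc}{H_{\mathrm{loc}}}
\newcommand{\Hdres}{H_{\mathrm{dres}}}
\newcommand{\heff}{h_{\mathrm{eff}}}
\newcommand{\hcl}{h_{\mathrm{cl}}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\av}[1]{\langle#1\rangle}
\renewcommand{\vec}[1]{\boldsymbol{#1}}

\newtheorem{theorem}{Theorem}
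\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\title{Dissipative effective dynamics for particles coupled to a quantized massless field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study $N$ heavy quantum particles, bound by an external potential and coupled to a massless scalar field or to the Maxwell field. The charges are of order one, there is no infrared cutoff, and $\eps=v/c$ is small. Radiation changes the energy of such a system appreciably after $\eps^{-3}$ orbital periods. We prove that the reduced state of the particles follows a Lindblad equation with three explicit jump operators. Up to logarithms, the error in trace norm after $t$ periods is $\eps+\eps^4t$, so the equation holds far beyond the damping time. No assumption is made on level spacings or on the classical dynamics.

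We deduce the Larmor law for energy losses of order one and, for a central potential, the classical inspiral of the orbit. If all classical orbits radiate, the particles reach their quantum ground state after $\Or(\eps^{-3}\log\eps^{-1})$ periods, and the Lindblad equation holds, with an error independent of time, up to any inverse power of $\eps$. The main tool is a bound on incoming photons which does not deteriorate as radiation is emitted.
\end{abstract}

\section{Introduction}

A bound system of slow classical charges, with $v/c=\eps\ll1$, evolves on three time scales. If time is counted in orbital periods, then
\begin{itemize}
\item for times of order one only the Coulomb forces matter;
\item for times of order $\eps^{-2}$ the Darwin interaction has a visible effect, but the motion is still conservative;
\item for times of order $\eps^{-3}$ the radiated energy is comparable to the binding energy, and the orbits shrink under the Abraham--Lorentz friction.
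\end{itemize}
The formal expansion is explained in \cite{LL}. For extended classical charges Kunze and Spohn \cite{KS} justified the friction term over a bounded number of periods; see also \cite{Sp}.

For a quantized field the conservative part of this picture is understood. Teufel \cite{Teu} derived the pair potentials from the massless Nelson model. Tenuta and Teufel \cite{TT} obtained the Darwin corrections, and Tenuta \cite{Ten} did the same for nonrelativistic quantum electrodynamics. The last two papers also compute the amplitude for the emission of one photon and, formally, the radiated power. They concern times at which the emission of even one photon is improbable. The dissipative dynamics which \cite{TT} expect beyond the Darwin order are the subject of this paper. To reach the damping time one has to follow the system through the emission of some $\eps^{-1}$ photons, each with an energy of order $\eps$.

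We now introduce the two models. We set $\hbar=c=1$. The particles are spinless and have mass $\eps^{-2}$, charges $e_j$ and positions $x=(\vec x_1,\dots,\vec x_N)$. The Hilbert space is $L^2(\R^{3N})\otimes\fock$, where $\fock$ is the photon Fock space. We write
\[
\hat p=-\I\eps\nabla_x,\quad \omega=|k|,\quad \kappa=k/|k|,\quad \Hf=\mathrm d\Gamma(\omega),\quad \Phi(f)=a(f)^*+a(f),
\]
and denote by $Q_0$ the projector on the vacuum $\Omega$. The form factor $\hat\varphi\in C_0^\infty(\R^3)$ is real, radial and equal to $(2\pi)^{-3/2}$ near $k=0$. The external potential $U$, for instance that of fixed smeared nuclei, is smooth and bounded with all its derivatives.

The \emph{Nelson Hamiltonian} is
\[
H_{\mathrm N}=\tfrac12\hat p^2+U(x)+\Hf+\Phi(\omega v(x)),\qquad v(x,k)=\sum_je_j\frac{\hat\varphi(k)}{\sqrt{2\omega^3}}\,\E^{-\I k\cdot\vec x_j}.
\]
The static field produces the potential $V(x)=U(x)-\norm{\omega^{1/2}v(x)}^2$. As in \cite{TT}, dressed particles are defined by $\cV_\sigma=\exp(\I\Phi(\I v\id_{\omega>\sigma}))$. Starting from the dressed vacuum, their reduced state at the macroscopic time $t$ is
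\begin{equation}\label{rhoN}
\rho(t)=\tr_\fock\big(\cV_\sigma^*\E^{-\I tH_{\mathrm N}/\eps}\cV_\sigma(\rho_0\otimes Q_0)\cV_\sigma^*\E^{\I tH_{\mathrm N}/\eps}\cV_\sigma\big).
\end{equation}
The parameter $\sigma$ enters the definition of the states, but not the Hamiltonian. We fix an arbitrarily large integer $n\ge4$, consider times $t\le\eps^{-n}$, and allow any $0<\sigma\le\eps^{2n+4}$.

The \emph{Pauli--Fierz Hamiltonian} is
\begin{equation}\label{H}
H=\frac12\sum_j\big(\hat{\vec p}_j-\eps e_j\Phi(\vec g\,\E^{-\I k\cdot\vec x_j})\big)^2+V(x)+\Hf,\qquad \vec g=\frac{\hat\varphi}{\sqrt{2\omega}}\,\vec\eta(\kappa).
\end{equation}
Here $\vec\eta$ stands for the two real transverse polarization vectors, and $V$ is $U$ plus the smeared Coulomb energy. Integrals over $k$ or $\kappa$ include the sum over polarizations. In this case
\begin{equation}\label{rhoPF}
\rho(t)=\tr_\fock\big(\E^{-\I tH/\eps}(\rho_0\otimes Q_0)\E^{\I tH/\eps}\big).
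\end{equation}
After dressing, the Nelson model also takes the form \eqref{H}, with the single polarization $\vec\eta=-\kappa$. We put
\[
\gamma=\frac1{6\pi}\quad\text{(Nelson)},\qquad\gamma=\frac1{3\pi}\quad\text{(Pauli--Fierz)}.
\]

Let $\Op$ be the $\eps$-Weyl quantization, $\hcl=\frac12p^2+V$ and $h=\Op(\hcl)$. The Darwin Hamiltonian, mass renormalization included, is
\begin{equation}\label{darwin}
h_{\mathrm D}=h-\eps^2\Op(q),\qquad q(x,p)=\int dk\,\frac1\omega\Big|\sum_je_j\,\vec g\cdot\vec p_j\,\E^{-\I k\cdot\vec x_j}\Big|^2.
\end{equation}
We consider \emph{bound motion}: we fix energies $E_0$, $E_1$ and assume throughout that
\begin{equation}\label{bound}
\inf V<E_0<E_1<\liminf_{|x|\to\infty}V(x),\qquad \rho_0=\id(h\le E_0)\rho_0 .
\end{equation}
Otherwise the density matrix $\rho_0$ is arbitrary and may depend on $\eps$. We choose $\vartheta\in C_0^\infty(\R^{6N})$, a real function of $\hcl$ which equals one for $\hcl\le E_2$, with some $E_2>E_1$. The dipole moment and its quantization are
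\[
\vec d=\sum_je_j\vec x_j,\qquad\vec D=\Op(\vartheta\vec d).
\]
Finally, $A\lesssim B$ means that $A\le C|\log\eps|^CB$ for small $\eps$, with $C$ independent of the times and of $\rho_0$.

\begin{theorem}[Dissipative effective dynamics; see section \ref{secdyn}]\label{main}
There is a self-adjoint operator $\heff$ on $L^2(\R^{3N})$, given in \eqref{heff} and independent of $\rho_0$ and $n$, with the following properties. With $\Pi=\id(\heff\le E_1)$,
\[
\norm{\heff-h}\lesssim\eps^2,\qquad\norm{(\heff-h_{\mathrm D})\Pi}\lesssim\eps^3 .
\]
Let $\Pi_E$ be the eigenprojections of $\heff$, and define
\begin{align}
\vec L&=\sum_{E<E'\le E_1}\Big(\frac{E'-E}{\eps}\Big)^{3/2}\,\Pi_E\,\vec D\,\Pi_{E'},\label{jump}\\
\cL\rho&=-\frac\I\eps[\heff,\rho]+\gamma\eps^2\sum_{a=1}^3\Big(L_a\rho L_a^*-\tfrac12\{L_a^*L_a,\rho\}\Big).\label{lindblad}
\end{align}
Then in both models, for $0\le s\le t\le\eps^{-n}$,
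\begin{equation}\label{mainest}
\norm{\rho(t)-\E^{(t-s)\cL}\rho(s)}_1\lesssim\eps+\eps^4(t-s).
\end{equation}
\end{theorem}

\begin{remark}
The semigroup $\E^{t\cL}$ is completely positive and trace preserving, and it leaves the states on the finite dimensional space $\mathrm{Ran}\,\Pi$ invariant. Since \eqref{mainest} is a bound in trace norm, it also controls the phases. At $t=\eps^{-3}$ these are sensitive to terms of order $\eps^4$ in the Hamiltonian, such as the Lamb shift, and $\heff$ contains them.
\end{remark}

The next result identifies the classical content of \eqref{lindblad}. Dots on phase space functions denote derivatives along the flow of $\hcl$, and $\vec J=\sum_j\vec x_j\times\vec p_j$.

\begin{theorem}[Larmor law on the damping time scale; see section \ref{seclarmor}]\label{larmor}
Let $F=f(\hcl)$ with $f$ smooth. If $V$ is invariant under simultaneous rotations of the particles, we also allow $F=f(\hcl,\vec J)$. For every $T>0$, as $\eps\to0$,
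\begin{multline}\label{balance}
\tr\big(\Op(\vartheta F)(\rho(t)-\rho_0)\big)\\
=\frac{\gamma\eps^3}{2}\int_0^tds\;\tr\Big(\Op\Big(\vartheta\sum_je_j\,\dddot{\vec d}\cdot\nabla_{\vec p_j}F\Big)\rho(s)\Big)+o(1),
\end{multline}
uniformly in $\rho_0$ and $0\le t\le T\eps^{-3}$. For $F=\hcl$ the symbol on the right can be replaced by $-\vartheta|\ddot{\vec d}|^2$.
\end{theorem}

The radiated power is thus $\eps^3|\ddot{\vec d}|^2/12\pi$ for the scalar field, as found formally in \cite{TT}, and twice this for the Maxwell field. For a central potential the balance equations close.

\begin{corollary}[Inspiral]\label{inspiral}
Let $N=1$ and $V=V(r)$, $r=|\vec x|$, with $V''+3V'/r>0$ for all $r\ge0$. Assume that $\tr(\Op(\vartheta f(\hcl,\vec J))\rho_0)\to\int f\,dm_0$ for all smooth $f$. Then for every $\tau\ge0$
\[
\lim_{\eps\to0}\tr\big(\Op(\vartheta f(\hcl,\vec J))\,\rho(\tau/\eps^3)\big)=\int f\circ\Xi_\tau\,dm_0,
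\]
where $\Xi_\tau$ is the flow of
\begin{equation}\label{averaged}
\frac{dE}{d\tau}=-\frac{\gamma e_1^2}2\,\av{V'(r)^2}_{E,\vec J},\qquad\frac{d\vec J}{d\tau}=-\frac{\gamma e_1^2}2\,\av{V'(r)/r}_{E,\vec J}\;\vec J,
\end{equation}
and $\av{\cdot}_{E,\vec J}$ is the time average over a classical orbit with energy $E$ and angular momentum $\vec J$.
\end{corollary}

The hypothesis holds for the attractive Coulomb potential of a smooth, compactly supported, nonnegative radial charge density which is positive at the origin.

To describe the end of the process we use the following condition.
\begin{itemize}
\item[(R)] In $\{V\le E_1\}$ the potential has only one critical point $x_*$, with positive definite Hessian. Moreover $\ddot{\vec d}$ does not vanish identically on any nonstationary orbit of energy at most $E_1$, nor on any nonzero solution of the equations linearized at $x_*$.
\end{itemize}
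For $N=1$ and $e_1\ne0$ the second sentence follows from the first.

\begin{theorem}[Decay to the ground state; see section \ref{secground}]\label{ground}
Assume (R). For small $\eps$ the operator $\heff$ has a simple ground state, with projector $P_{\mathrm g}$, and there is a constant $C_0$ such that
\begin{align*}
\norm{\rho(t)-\E^{t\cL}\rho_0}_1&\lesssim\eps&&\text{for }0\le t\le\eps^{-n},\\
\norm{\rho(t)-P_{\mathrm g}}_1&\lesssim\eps&&\text{for }C_0\,\eps^{-3}|\log\eps|\le t\le\eps^{-n}.
\end{align*}
\end{theorem}

\begin{remark}
Our setting differs from that of \cite{TT} in two respects. The ultraviolet cutoff is smooth instead of sharp, and \eqref{bound} requires an external potential. We do not treat a freely moving center of mass.
\end{remark}

The proof of theorem \ref{main} has three parts. First we dress the particles so that the coupling to the field becomes of order $\eps^2$. For frequencies above $\eps$ we use the velocity dependent dressing of \cite{TT,Ten}, and for lower frequencies we pass to the dipole gauge. Then we show that the annihilation operators of \emph{incoming} photons are small on the evolved state, although that state is far from the vacuum. Finally we add to each observable of the particles a corrector containing only incoming fields. This is a version of the perturbed test function method \cite{PSV}. The errors add up linearly in time because $\E^{t\cL}$ is a contraction, so no semiclassical approximation over long times is needed.

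Let us compare with other derivations of master equations. The weak coupling limit of Davies \cite{Da} concerns a fixed small system and a bounded number of lifetimes. For fixed finite level systems there are results for all times, due to De Roeck and Kupiainen \cite{DK} at zero temperature and to Merkli \cite{Me} at positive temperature. Here the number of levels is of order $\eps^{-3N}$, and the Bohr frequencies need not be separated on the scale of the line widths. Jump operators which contain the square root of the spectral density, as in \eqref{jump}, were proposed for such situations in \cite{KFW,Dav,NR}.

The closest result is that of Nathan and Rudner \cite{NR}, from whom we take the passage from the Redfield to the Lindblad form (step 3 of proposition \ref{master}). For a bounded coupling, linear in a Gaussian field, they bound the error per unit time by $\Gamma^2\tau_c$, where $\Gamma$ measures the integrated field correlations and $\tau_c$ is the correlation time. For \eqref{H} the virtual photons make $\Gamma$ of order $\eps$ and $\Gamma\tau_c$ at least of order $\eps^2$. Even if the quadratic coupling is ignored, this bound is not small at the damping time.

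In different scalings, spontaneous emission by molecules with moving nuclei is treated in \cite{TW}, higher order Hamiltonian corrections for a tracer particle in \cite{CM}, and the classical limit to the Newton--Maxwell equations in \cite{JL}.

Section \ref{secprel} collects the basic estimates. The dressing is constructed in section \ref{secdress}, and the dressed Hamiltonian is expanded in section \ref{secham}. Theorem \ref{main} is proved in section \ref{secdyn} and its consequences in section \ref{secrad}.

\section{Preliminary facts}\label{secprel}

We write $\Ot(\eps^m)$ for a quantity whose norm is $\lesssim\eps^m$, and $\av s=(1+s^2)^{1/2}$ for real $s$. The constants, and the required smallness of $\eps$, may depend on the integer parameters of a statement. We use without further comment the standard semiclassical calculus: composition, $L^2$-boundedness, functional calculus, the sharp G\aa rding inequality and Egorov's theorem for bounded times \cite{DS,Zw}.

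\subsection{Fock space and form factors}

We need the usual bounds
\begin{align}
\norm{a^\#(f_1)\cdots a^\#(f_l)(\Hf+1)^{-l/2}}&\le C_l\prod_i\norm{(1+\omega^{-1/2})f_i},\label{hfbound}\\
\norm{a(f_1)^*\cdots a(f_l)^*\Psi}&\le C_l\sum_{I\subset\{1,\dots,l\}}\ \prod_{i\notin I}\norm{f_i}\ \Big\lVert\prod_{i\in I}a(f_i)\Psi\Big\rVert .\label{creation}
\end{align}
The second one follows by normal ordering the square of the left side.

All form factors will be supported in a fixed ball. For $r=1,2$ let
\[
|F|_r=\max_{j\le6}\ \sup_k\ \omega^{-1/2}(\eps+\omega)^r\,|(\omega\partial_\omega)^jF(k)|.
\]
We call $F$ \emph{regular} if $|F|_1\le1$ and \emph{singular} if $|F|_2\le1$. Up to a constant factor, a regular function is also singular, and multiplication by $\omega$ preserves both classes. The transform
\[
\check F(y,\kappa)=(2\pi)^{-1/2}\int_0^\infty d\omega\,\omega F(\omega\kappa)\,\E^{\I\omega y},\qquad y\in\R,
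\]
is an isometry into $L^2(dy\,d\kappa)$, and it maps $\E^{\I\omega s}F$ to $\check F(y+s,\kappa)$.

\begin{lemma}\label{corr}
Let $F$ and $G$ be singular or regular.
\begin{enumerate}
\item $\norm F\lesssim1$ and $\norm{\omega^{-1/2}F}\lesssim\eps^{-1/2}$. If $F$ is regular, $\norm{\omega^{-1/2}F}\lesssim1$.
\item For $s\ge0$,
\[
\int_s^\infty du\,|\av{F,\E^{-\I\omega u}G}|\lesssim\eps^{-1}\av{\eps s}^{-2}.
\]
The factor $\eps^{-1}$ can be omitted if $F$ or $G$ is regular. If both are regular, $|\av{F,\E^{-\I\omega s}G}|\lesssim\av s^{-2}$.
\item $\int dy\,(1+\eps|y|)\sup_\kappa|\check F(y,\kappa)|\lesssim\eps^{-1/2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Point 1 is a direct integration. For the others we insert a smooth dyadic partition of unity, $\omega\sim\lambda\le C$, and integrate by parts up to six times in $\omega$. If $|F|_r,|G|_{r'}\le1$ this gives
\[
|\av{F,\E^{-\I\omega u}G}|\le C\sum_\lambda\frac{\lambda^4\av{\lambda u}^{-6}}{(\eps+\lambda)^{r+r'}},\qquad
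|\check F(y,\kappa)|\le C\sum_\lambda\frac{\lambda^{5/2}\av{\lambda y}^{-6}}{(\eps+\lambda)^{2}} .
\]
For $r=r'=1$ the first sum is $\Or(\av u^{-2})$. Since $\av{\lambda s}^{-1}\le\lambda^{-1}(\eps+\lambda)\av{\eps s}^{-1}$, its integral over $u\ge s$ is at most $C\av{\eps s}^{-2}\sum_\lambda\lambda(\eps+\lambda)^{2-r-r'}$. This proves point 2. The integral in point 3 is at most $C\sum_\lambda\lambda^{1/2}(\eps+\lambda)^{-1}$.
\end{proof}

\subsection{Operators on the particle space}

Let $\mathcal P$ be the class of operators $\Op(a)$ such that each Schwartz seminorm of $a$ is $\lesssim1$. It is an algebra, its elements are $\Ot(1)$, and
\begin{equation}\label{gain}
[\mathcal P,\mathcal P]\subset\eps\mathcal P,\qquad[h,\mathcal P]\subset\eps\mathcal P .
\end{equation}
A \emph{term of order $m$ and degree $l$} is a normally ordered series
\[
T=\eps^m\sum_iP_i\otimes a^\#(F_{i,1})\cdots a^\#(F_{i,l}),
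\]
where the sum over $i$ of each Schwartz seminorm of the symbols of the $P_i$ is $\lesssim1$, and each of the $l$ places is occupied either by regular or by singular form factors. The number of singular places is denoted by $b(T)$.

Let $\cN=h+\Hf+1+\sup|V|$. Commutation with $\cN$ preserves the type of a term. Hence \eqref{hfbound} and lemma \ref{corr} give
\begin{equation}\label{termbound}
\norm{\cN^jT\Psi}\lesssim\eps^{m-b(T)/2}\,\norm{\cN^{j+l/2}\Psi},\qquad j=0,1,\dots
\end{equation}

For self-adjoint $A,A'$, bounded $B$ and $E>E'$ we have
\begin{equation}\label{gap}
\norm{\id(A\ge E)\,B\,\id(A'\le E')}\le(E-E')^{-1}\norm{AB-BA'},
\end{equation}
as one sees by integrating the derivative of $\E^{-sA}\id(A\ge E)B\id(A'\le E')\E^{sA'}$ over $s\ge0$. For $A=A'$, iteration gives the bound $(E-E')^{-j}\norm{\mathrm{ad}_A^jB}$.

We also need functions of the Bohr frequency. Given a particle Hamiltonian $h_*$, put $\nu P=-\eps^{-1}[h_*,P]$ and $\dot P=-\I\nu P$. If $f(\lambda)=\int dt\,\hat f(t)\E^{-\I\lambda t}$ with $\hat f\in L^1$, let
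\begin{equation}\label{calculus}
f(\nu)P=\int dt\,\hat f(t)\,\E^{\I th_*/\eps}P\,\E^{-\I th_*/\eps}.
\end{equation}
If all $\nu^jP$ are bounded, this multiplicative calculus extends to functions $f=(1+\lambda^2)^mf_0$ with $\hat f_0\in L^1$. By the dyadic argument of lemma \ref{corr}, it suffices that $f$ vanishes for $\lambda\le0$ and that, for some $a>0$,
\begin{equation}\label{multiplier}
|(\lambda\partial_\lambda)^jf|\le C\lambda^a\av\lambda^{2m-a-1/2},\qquad j\le3 .
\end{equation}
If $a>1$, then $t\hat f_0\in L^1$ as well. In particular this applies to $\lambda_+^{3/2}$ with $m=1$.

\subsection{The Nelson model}

\begin{lemma}
For $t\le\eps^{-n}$ the state \eqref{rhoN} differs by $\Or(\eps)$ in trace norm from \eqref{rhoPF}, where $H$ is taken with $\vec\eta=-\kappa$.
\end{lemma}

\begin{proof}
Let $v_\sigma=v\id_{\omega>\sigma}$. The unitary $\cV_\sigma$ preserves $D(\cN)$, and
\[
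\cV_\sigma^*a(k)\cV_\sigma=a(k)-v_\sigma,\qquad\cV_\sigma^*\hat p\,\cV_\sigma=\hat p+\eps\Phi(\I\nabla_xv_\sigma),
\]
see \cite[sections 3 and 4]{TT}. Therefore $\cV_\sigma^*H_{\mathrm N}\cV_\sigma$ is \eqref{H} with $\vec g$ replaced by $\vec g\id_{\omega>\sigma}$, plus $\Phi(\omega(v-v_\sigma))+\norm{\omega^{1/2}(v-v_\sigma)}^2$. By \eqref{hfbound} it differs from $H$ by $\Or(\sigma^{1/2})$ relative to $\cN$. For small $\eps$ the graph norms of $H$ and $\cN$ are uniformly equivalent, so Duhamel's formula gives the error $\Or(\sigma^{1/2}t/\eps)$.
\end{proof}

From now on we consider only \eqref{H}. In both models $\vec\eta\otimes\vec\eta$, summed over polarizations, is even in $\kappa$, and
\begin{equation}\label{gamma}
\frac1{8\pi^2}\int d\kappa\,\eta_a\eta_b=\gamma\,\delta_{ab}.
\end{equation}

\section{The dressing operators}\label{secdress}

\subsection{Soft photons and localization}

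Let $\zeta=\zeta_0(\omega/\eps)$, where $\zeta_0$ is smooth and real, equal to one on $[0,1]$ and to zero on $[2,\infty)$. Fix an open ball in $\R^{3N}$ containing the projection of $\mathrm{supp}\,\vartheta$, and a real $\theta\in C_0^\infty$ equal to one on this ball. The unitary
\[
\cU=\exp\big(\I\,\theta(x)\,\vec d(x)\cdot\Phi(\zeta\vec g)\big)
\]
is uniformly bounded on $D(\cN)$. The field in its exponent commutes with the fields in \eqref{H}, by the symmetry $k\to-k$. On the ball we therefore have
\begin{multline}\label{gauge}
\cU^*H\cU=\frac12\sum_j\Big(\hat{\vec p}_j-\eps e_j\Phi\big((\E^{-\I k\cdot\vec x_j}-\zeta)\vec g\big)\Big)^2+V+\Hf\\
+\vec d\cdot\Phi(\I\omega\zeta\vec g)+\norm{\omega^{1/2}\zeta\,\vec g\cdot\vec d}^2 .
\end{multline}
We expand the exponentials, normal order, drop the constant $c_\eps=\frac12\eps^2\norm{\vec g}^2\sum_je_j^2$, and cut off the coefficients in phase space. For $\alpha\in\mathbb N_0^3$ let
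\begin{gather*}
\vec G_\alpha=(-\I k)^\alpha\vec g,\qquad\tilde{\vec G}_\alpha=\vec G_\alpha-\delta_{\alpha0}\,\zeta\vec g,\\
\vec P_0=-\frac\I\eps[h,\vec D],\qquad\vec P_\alpha=-\Op\Big(\vartheta\sum_je_j\vec p_j\frac{\vec x_j^\alpha}{\alpha!}\Big)\quad(\alpha\ne0).
\end{gather*}
The result is
\begin{align*}
\Hloc&=h+\Hf+\vec D\cdot\Phi(\I\omega\zeta\vec g)+\eps\sum_\alpha\vec P_\alpha\cdot\Phi(\tilde{\vec G}_\alpha)+W_2+\eps^3\Op(\vartheta r_\eps),\\
W_2&=\frac{\eps^2}2\sum_{\alpha,\alpha'}\Op\Big(\vartheta\sum_je_j^2\frac{\vec x_j^{\alpha+\alpha'}}{\alpha!\,\alpha'!}\Big):\!\Phi(\tilde{\vec G}_\alpha)\cdot\Phi(\tilde{\vec G}_{\alpha'})\!:\,,
\end{align*}
where
\[
\eps^3r_\eps=\norm{\omega^{1/2}\zeta\vec g\cdot\vec d}^2+\frac{\eps^2}2\sum_je_j^2\big(\norm{(\E^{-\I k\cdot\vec x_j}-\zeta)\vec g}^2-\norm{\vec g}^2\big).
\]
The function $r_\eps$ and its derivatives are locally bounded, uniformly in $\eps$. Up to factors $C^{1+|\alpha|}$, the functions $\tilde{\vec G}_\alpha$ and $(1-\zeta)\vec G_\alpha$ are regular, while $\eps^{-2}\omega\zeta\vec g$ and $\eps^{-2}\zeta\vec G_\alpha$, $\alpha\neq0$, are singular. Because of the factorials all the series are finite sums of terms.

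By \eqref{termbound}, $\Hloc-h-\Hf$ is $\Ot(\eps)$ from $D(\cN^{j+1})$ to $D(\cN^j)$. A Neumann series shows that $\Hloc$ is self-adjoint and that $\Hloc^j$ and $\cN^j$ have uniformly equivalent graph norms.

\begin{proposition}\label{local}
Let $E\le E_1$ and $\chi\in C_0^\infty((-\infty,E))$. Then
\[
\cN\,\id(h\ge E)\,\chi(\Hloc)=\Or(\eps^\infty),\qquad(\cU^*H\cU-c_\eps-\Hloc)\,\chi(\Hloc)=\Or(\eps^\infty).
\]
\end{proposition}

\begin{proof}
Choose $E'<E$ above the support of $\chi$, and $f\in C_0^\infty((-\infty,E))$ with $\lambda+f(\lambda)\ge E'$ on the spectrum of $h$. The interaction in $\Hloc$ is form bounded by $o(1)(\Hf+1)$. Hence $H_+=\Hloc+f(h)\ge E'-o(1)$, and $\chi(H_+)=0$. By the Helffer--Sj\"ostrand formula, $\chi(\Hloc)$ is the integral of
\[
(H_+-z)^{-1}f(h)(\Hloc-z)^{-1}
\]
against a compactly supported function which is $\Or(|\mathrm{Im}\,z|^\infty)$. By \eqref{gain}, $\mathrm{ad}_h^j(H_+-z)^{-1}=\Ot(\eps^j)|\mathrm{Im}\,z|^{-j-1}$. Thus \eqref{gap} gives $\id(h\ge E)\chi(\Hloc)=\Or(\eps^\infty)$. Since $\cN^2\chi(\Hloc)$ is uniformly bounded, the first claim follows by interpolation.

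For the second claim we may therefore insert $f_1(h)$ in front of $\chi(\Hloc)$, where $f_1\in C_0^\infty((-\infty,E_2))$ equals one on $[\inf V,E_1]$. Modulo $\Or(\eps^\infty)$, the symbol of $f_1(h)$ is supported in a compact subset of $\{\hcl<E_2\}$. We may then also insert a cutoff in $x$ supported in the ball, and use the expansion of \eqref{gauge}. On $\{\hcl<E_2\}$ its coefficients have the same symbols as those of $\Hloc+c_\eps$, modulo $\Or(\eps^\infty)$. Each difference is $\Or(\eps^\infty)$ after composition with $f_1(h)$, with constants summable in $\alpha,\alpha'$.
\end{proof}

\subsection{Hard photons}

The coupling of order $\eps$ in $\Hloc$ is $T_1=\eps\sum_\alpha\vec P_\alpha\cdot\Phi((1-\zeta)\vec G_\alpha)$. We remove it by means of
\[
S=\eps\sum_\alpha\vec P_\alpha\cdot\Phi\big(-\I\omega^{-1}(1-\zeta)\vec G_\alpha\big),\qquad\I[S,\Hf]=-T_1 .
\]
The form factors of $S$ are singular. By \eqref{termbound}, $S$ and its iterated commutators with $\cN$ are $\Ot(\eps^{1/2})$ relative to $\cN^{1/2}$. Hence $S$ is essentially self-adjoint by the commutator theorem \cite[section X.5]{RS}, and Gronwall's inequality shows that $\E^{\I sS}$, $|s|\le1$, is uniformly bounded on each $D(\cN^j)$.

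\section{The dressed Hamiltonian}\label{secham}

We define the dressed Hamiltonian, and a first approximation to $\heff$, by
\[
\Hdres=\E^{\I S}\Hloc\E^{-\I S},\qquad\tilde h=\sum_{j=0}^4\frac1{j!}\av{\Omega,(\I\,\mathrm{ad}_S)^j\Hloc\,\Omega}_\fock .
\]
Until further notice, $\nu$ and dots on operators refer to $\tilde h$. Let $W_1=\int dk\,(\cG(k)a(k)^*+\cG(k)^*a(k))$, where
\begin{multline}\label{G}
\cG=\I\omega\zeta\,\vec g\cdot\vec D+\eps\zeta\sum_{\alpha\ne0}\vec G_\alpha\cdot\vec P_\alpha\\
+\I\eps^2\,\frac{1-\zeta}\omega\Big(-\vec g\cdot\ddot{\vec D}+\sum_{\alpha\ne0}\vec G_\alpha\cdot\dot{\vec P}_\alpha\Big).
\end{multline}

\begin{proposition}\label{expansion}
We have $\tilde h-h\in\eps^2\mathcal P$. Up to $\Ot(\eps^3)$, this difference is the quantization of a symbol equal to $-\eps^2q$ on $\{\hcl<E_2\}$. For every $\ell\ge5$,
\[
\Hdres=\tilde h+\Hf+W+R_\ell,\qquad W=W_1+W_2+W_3,
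\]
where $\norm{\cN^jR_\ell\Psi}\lesssim\eps^{3\ell/4}\norm{\cN^{j+\ell+2}\Psi}$ and $W$ is a finite sum of terms. A term of order $m$ in $W$ has at most $m/2$ singular factors. Moreover:
\begin{enumerate}
\item $W_1$ has order 2 and degree 1;
\item $W_2$ has order 2 and degree 2, and both factors are regular;
\item each term of $W_3$ has either order 3 and a regular factor, or order 4 and positive degree, or order at least 5.
\end{enumerate}
\end{proposition}

\begin{proof}
For a field monomial $M$,
\[
[P\otimes\Phi(F),P'\otimes M]=P'P\otimes[\Phi(F),M]+[P,P']\otimes\Phi(F)M .
\]
By \eqref{gain} and normal ordering, $\mathrm{ad}_S$ therefore maps a term of order $m$ to terms of two kinds:
\begin{itemize}
\item terms of order $m+1$, in which one factor has been removed;
\item terms of order $m+2$, in which one singular factor has been added or one factor removed.
\end{itemize}
Also $[S,h]$ has order 2 and one singular factor, and $\I[S,\Hf]=-T_1$. By induction, for $j\ge1$ the terms of $\mathrm{ad}_S^j\Hloc$ have order $m\ge j$, degree at most $j+2$ and at most $m/2$ singular factors. We expand $\E^{\I sS}\Hloc\E^{-\I sS}$ to order $\ell-1$ in $s$. The integral remainder $R_\ell$ is bounded by \eqref{termbound}.

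In the Taylor polynomial $T_1$ cancels. The terms of order 2 are $W_2$, the linear terms
\[
\vec D\cdot\Phi(\I\omega\zeta\vec g)+\eps\sum_{\alpha\ne0}\vec P_\alpha\cdot\Phi(\zeta\vec G_\alpha)+\I[S,h],
\]
and the contraction in $\frac\I2[S,T_1]$. Up to $\Ot(\eps^3)$, the last one has on $\{\hcl<E_2\}$ the symbol
\[
-\eps^2\Big\lVert\omega^{-1/2}(1-\zeta)\sum_je_j\,\vec g\cdot\vec p_j\,\E^{-\I k\cdot\vec x_j}\Big\rVert^2=-\eps^2q+\Or(\eps^3).
\]
This proves the claims on $\tilde h$. The linear terms are given by \eqref{G} with dots referring to $h$. Replacing $h$ by $\tilde h$ in these dots produces terms of order 4 and degree 1, which we include in $W_3$.

A term of order 3 and positive degree arises only by adding a factor to $T_1$ or by removing one from $W_2$. In both cases a regular factor is left. Terms of degree zero which are not in $\tilde h$ come from $j\ge5$.
\end{proof}

\section{The effective dynamics}\label{secdyn}

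By convexity it suffices to prove \eqref{mainest} for $\rho_0=|\psi\rangle\langle\psi|$. In this section we use the microscopic time $u=t/\eps\in[0,\eps^{-n-1}]$ and put
\[
\Psi_u=\E^{-\I u\Hdres}(\psi\otimes\Omega).
\]
Conservation of energy and the bounds of section \ref{secdress} give
\begin{equation}\label{moments}
\norm{\cN^j\Psi_u}\lesssim1\qquad\text{for every }j .
\end{equation}

\subsection{Incoming photons}

We call $F=\E^{\I\omega s}F^\circ$ \emph{incoming with delay $s$} if $s\ge0$ and $F^\circ$ is singular or regular, and we apply the same adjective to $F$. Its weight is
\[
\mathrm w(F)=\eps\av{\eps s}^{-2}\quad\text{(singular)},\qquad\mathrm w(F)=\eps^2\av{\eps s}^{-2}\quad\text{(regular)}.
\]
By lemma \ref{corr}, for every form factor $G$ occurring in $W$,
\begin{equation}\label{weight}
\eps^2\int_0^\infty du\,|\av{F,\E^{-\I\omega u}G}|\lesssim\mathrm w(F),
\end{equation}
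with an additional factor $\eps$ on the right if $F$ is singular and $G$ is regular.

\begin{proposition}\label{incoming}
Let $F_1,\dots,F_l$ be incoming, $l\ge1$, and let $s$ be the delay of $F_1$. For every $M$,
\begin{equation}\label{in1}
\norm{a(F_1)\cdots a(F_l)\Psi_u}\lesssim\mathrm w(F_1)+\eps^M .
\end{equation}
If $l\ge2$, then also
\begin{equation}\label{in2}
\norm{a(F_1)\cdots a(F_l)\Psi_u}\lesssim\eps^2\av{\eps s}^{-2}+\eps^M .
\end{equation}
The bounds are uniform in $u$ and in the $F_i$.
\end{proposition}

\begin{proof}
Let $A(u')=\prod_ia(\E^{\I\omega u'}F_i)$. Since $A(u)\Psi_0=0$, Duhamel's formula gives
\begin{equation}\label{duhamel}
A(0)\Psi_u=-\I\int_0^udu'\,\E^{-\I u'\Hdres}\,[A(u'),W+R_\ell]\,\Psi_{u-u'} .
\end{equation}
By \eqref{moments}, the contribution of $R_\ell$ is smaller than any given power of $\eps$ if $\ell$ is large.

Consider a term $T$ of order $m$ in $W$, and normal order $[A(u'),T]$. Each summand contains at least one contraction. We use \eqref{weight} to integrate one of them, choosing that of $F_1$ if it is present; the others are $\lesssim1$. The remaining creation operators are eliminated by \eqref{creation}. What is left is the norm of a product, possibly empty, of incoming annihilation operators applied to $\Psi_{u-u'}$. This product contains the uncontracted $F_i$, with increased delays, and some of the factors of $T$. Its supremum is multiplied by
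\begin{equation}\label{prefactor}
\eps^{m-2}\mathrm w(F_1)\quad\text{if $F_1$ is contracted},\qquad\eps^{m-1}\quad\text{otherwise}.
\end{equation}

Let $b$ be the number of singular $F_i$. We show by induction on $j$ that, for all $l\ge1$,
\[
\norm{a(F_1)\cdots a(F_l)\Psi_u}\lesssim\mathrm w(F_1)+\eps^{(j-b)/2}.
\]
For $j=0$ this follows from \eqref{hfbound} and \eqref{moments}. Assume it for $j$. The product left over in \eqref{duhamel} has at most $b+m/2$ singular factors. Its norm is therefore $\lesssim1+\eps^{(j-b)/2-m/4}$, and the $1$ can be replaced by $\mathrm w(F_1)$ if $F_1$ is not contracted. Multiplying by \eqref{prefactor} and using $\mathrm w(F_1)\le\eps$, we obtain in both cases
\[
\mathrm w(F_1)+\eps^{(j-b)/2+3m/4-1}.
\]
Since $m\ge2$, this closes the induction and proves \eqref{in1}.

For \eqref{in2} we may assume that $F_1$ is singular. We use \eqref{duhamel} once more, now with \eqref{in1}. If $F_1$ is not contracted we get $\eps(\mathrm w(F_1)+\eps^M)$. If it is contracted with $W_1$, then $F_2$ is left over and supplies a factor $\eps$. If it is contracted with $W_2$, the additional factor $\eps$ comes from \eqref{weight}, and for $W_3$ it comes from $m\ge3$.
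\end{proof}

\begin{corollary}\label{undress}
We have $\norm{\rho(\eps u)-\tr_\fock|\Psi_u\rangle\langle\Psi_u|}_1\lesssim\eps$. Moreover, for each fixed $E>E_0$,
\begin{equation}\label{energy}
\norm{\id(h\ge E)\Psi_u}\lesssim\eps^2 .
\end{equation}
\end{corollary}

\begin{proof}
Take $E_0<E'<\min(E,E_1)$ and $\chi\in C_0^\infty((-\infty,E'))$ equal to one on $[\inf V,E_0]$. On vectors $\phi\otimes\Omega$ with $\phi\in\mathrm{Ran}\,\id(h\le E_0)$, the operator $\Hdres-h-\Hf$ is $\Ot(\eps^2)$. The Helffer--Sj\"ostrand formula gives $\chi(\Hdres)\Psi_0=\Psi_0+\Ot(\eps^2)$. Hence
\begin{equation}\label{chiloc}
\E^{-\I S}\Psi_u=\chi(\Hloc)\E^{-\I S}\Psi_u+\Ot(\eps^2).
\end{equation}
By \eqref{gain} we have $\mathrm{ad}_h^2(\E^{\I S})\cN^{-1}=\Ot(\eps^2)$, so \eqref{gap} yields $\id(h\ge E)\E^{\I S}\id(h\le E')\cN^{-1}=\Ot(\eps^2)$. Together with \eqref{chiloc} and proposition \ref{local} this proves \eqref{energy}.

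The same proposition, \eqref{chiloc} and Duhamel's formula give
\[
\E^{-\I u(H-c_\eps)}\cU\E^{-\I S}\Psi_0=\cU\E^{-\I S}\Psi_u+\Ot(\eps^2).
\]
It remains to show that $(\cU\E^{-\I S}-1)\Psi_u=\Ot(\eps)$. Its norm is at most $\norm{S\Psi_u}+C\norm{\Phi(\zeta\vec g)\Psi_u}$. The first summand is $\lesssim\eps$ by \eqref{creation} and \eqref{in1}. For the second one note that $\norm{\zeta\vec g}=\Or(\eps)$, and split $\zeta\vec g$ by means of $\zeta_0(\omega/\eps^2)$. The part with $\omega\ge\eps^2$ is a bounded multiple of a singular function, so \eqref{in1} applies to it. The other part $f$ satisfies $\norm{a(f)\Psi_u}\le\norm{\omega^{-1/2}f}\,\norm{\Hf^{1/2}\Psi_u}\lesssim\eps$.
\end{proof}

\subsection{The master equation}

Let $\beta_s(P)=\E^{\I s\tilde h}P\E^{-\I s\tilde h}$, and define the particle operators
\begin{gather*}
X(y,\kappa)=\beta_y\big(\check\cG(y,\kappa)\big),\qquad L_\kappa=\int dy\,X(y,\kappa),\\
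Z=\int d\kappa\iint_{y'>y}dy\,dy'\,X(y,\kappa)^*X(y',\kappa).
\end{gather*}
By lemma \ref{corr}, for every $j$,
\begin{equation}\label{Xbound}
\int dy\,(1+\eps|y|)\sup_\kappa\norm{\nu^jX(y,\kappa)}\lesssim\eps^{3/2}.
\end{equation}
Let $w$ be the map $\phi\mapsto W_2(\phi\otimes\Omega)$, with values in the two-photon sector. The effective Hamiltonian is
\begin{equation}\label{heff}
\heff=\tilde h+\Delta,\qquad\Delta=\frac\I2(Z-Z^*)-w^*\Hf^{-1}w .
\end{equation}
By \eqref{Xbound} and lemma \ref{corr}, $\nu^j\Delta=\Ot(\eps^3)$ for all $j\ge0$. If $V$ is rotation invariant, then $\Hloc$, $S$, $W_1$ and $W_2$ are invariant under joint rotations of particles and field. In that case $\heff$ is rotation invariant too.

We write $\cD_L(O)=L^*OL-\frac12\{L^*L,O\}$, summed over the components if $L$ is a vector, and $\av\cdot_u$ for the expectation in $\Psi_u$.

\begin{proposition}\label{master}
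Let $O=O(u)$ be operators on $L^2(\R^{3N})$ with $\norm O\le1$. Assume that $\beta_u(O(u))$ is strongly $C^1$ and that $B=\partial_uO+\I[\tilde h,O]$ is $\Ot(\eps^3)$. Then there is a function $c(u)=\Ot(\eps^2)$ such that
\[
\frac d{du}\big(\av O_u+c(u)\big)=\Big\langle B+\I[\Delta,O]+\int d\kappa\,\cD_{L_\kappa}(O)\Big\rangle_u+\Ot(\eps^5).
\]
\end{proposition}

\begin{proof}
The derivatives below exist in the interaction picture of $\tilde h+\Hf$. We take $\ell$ and $M$ so large that $R_\ell$ and all contributions of $\eps^M$ are negligible. Let $P$ be any bounded particle operator, and consider a normally ordered product of $l\ge1$ incoming factors, one of which, $F$, has delay $s$. Letting the creation operators act on the left and using proposition \ref{incoming}, we find
\begin{equation}\label{expect}
|\av{P\,a^\#(F_1)\cdots a^\#(F_l)}_u|\lesssim\norm P\,(\eps^r\av{\eps s}^{-2}+\eps^M).
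\end{equation}
Here $r=1$ always, and $r=2$ if $l\ge2$ or if $F$ is regular.

Let $Y$ be the sum of $W_1$ and of the parts $a^*a^*$ and $aa$ of $W_2$. By \eqref{expect} and proposition \ref{expansion},
\begin{equation}\label{rest}
|\av{[W,P]}_u|\lesssim\eps^3\norm P,\qquad|\av{[W-Y,P]}_u|\lesssim\eps^5\norm P .
\end{equation}
For the part $a^*a$ of $W_2$ we have applied \eqref{in1} on both sides.

\emph{Step 1: the field corrector.} Let $Y(s)=\E^{\I s(\tilde h+\Hf)}Y\E^{-\I s(\tilde h+\Hf)}$. Its form factors are incoming with delay $s$. With $\delta=\eps^3$ we put
\[
K(O)=\I\int_0^\infty ds\,\E^{-\delta s}\,[Y(s),O].
\]
By \eqref{expect}, $|\av{K(P)}_u|\lesssim\eps^2\norm P$. An integration by parts gives
\[
\partial_uK(O)+\I[\tilde h+\Hf,K(O)]=K(B)-\I[Y,O]+\delta K(O).
\]
The expectations of $K(B)$ and $\delta K(O)$ are $\Ot(\eps^5)$. Using \eqref{rest} we obtain
\begin{equation}\label{step1}
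\frac d{du}\av{O+K(O)}_u=\av B_u-\int_0^\infty ds\,\E^{-\delta s}\av{[W,[Y(s),O]]}_u+\Ot(\eps^5).
\end{equation}

\emph{Step 2: reduction to the vacuum.} We normal order the products of a term $T$ of $W$, of order $m$, with a term of $Y(s)$. They carry the factor $\eps^{m+2}$. If $T$ has degree zero, then $m\ge5$ and \eqref{expect} suffices. Otherwise there are the following cases.
\begin{itemize}
\item There is no contraction. Then \eqref{expect} holds with $r=2$, and the integral over $s$ is $\lesssim\eps^{m+2}\eps^2\eps^{-1}\le\eps^5$.
\item There is a contraction and $m\ge4$. Its integral is $\lesssim\eps^{-1}$ by lemma \ref{corr}, so we get $\eps^{m+1}\le\eps^5$.
\item There is a contraction and $m=3$. Then $T$ has a regular factor. If this factor is contracted, the integral is $\lesssim1$. If not, it contributes $\eps^2$, which more than compensates the $\eps^{-1}$. In both cases we get at most $\eps^5$.
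\item There is a contraction, $m=2$, and a field operator is left over. Then one of the two terms has degree two, so the contraction involves a regular factor and its integral is $\lesssim1$. The remaining fields contribute $\eps$, and we get $\eps^5$.
\end{itemize}
Only the complete contractions with $m=2$ survive, that is, the Fock vacuum expectation of $[Y,[Y(s),O]]$. In these we may drop $\E^{-\delta s}$. Indeed the first moment of a contraction is $\lesssim\eps^{-2}$ by lemma \ref{corr}, so the error is $\lesssim\eps^4\delta\eps^{-2}=\eps^5$. With $y_s:\phi\mapsto Y(s)(\phi\otimes\Omega)$, the second term on the right of \eqref{step1} becomes the expectation of
\begin{equation}\label{redfield}
\mathcal R(O)=\int_0^\infty ds\,\big(y_0^*Oy_s+y_s^*Oy_0-y_0^*y_sO-Oy_s^*y_0\big).
\end{equation}
This is the sum of a one-photon part $\mathcal R_1$ and a two-photon part $\mathcal R_2$.

In $\mathcal R_2$ the product of the two contractions is $\Ot(\av s^{-4})$, and $\norm{\beta_s(P)-P}\lesssim\eps s$ for $P\in\mathcal P$. With an error $\Ot(\eps^5)$ we can thus replace the two-photon part of $y_s$ by $\E^{\I s\Hf}w$. The integration over $s$ turns $\E^{\pm\I s\Hf}$ into $\pm\I\Hf^{-1}$. The first two summands in \eqref{redfield} cancel, and
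\begin{equation}\label{R2}
\mathcal R_2(O)=-\I[w^*\Hf^{-1}w,O]+\Ot(\eps^5).
\end{equation}

\emph{Step 3: the Lindblad form.} The one-photon part of $y_s$ has the transform $\beta_s(\check\cG(y+s,\kappa))=\beta_{-y}(X(y+s,\kappa))$. Write $X=X(y,\kappa)$, $X'=X(y',\kappa)$ and
\[
\mathfrak r(O)=X^*OX'+X'^*OX-X^*X'O-OX'^*X .
\]
Let $\int_>$ denote the integral over $\kappa$ and $y'>y$. By Plancherel's theorem, $\mathcal R_1=\int_>\beta_{-y}\circ\mathfrak r\circ\beta_y$. On the other hand $Z+Z^*=\int d\kappa\,L_\kappa^*L_\kappa$, so that
\begin{equation}\label{R0}
\mathcal R_0(O):=\int_>\mathfrak r(O)=\I\Big[\frac\I2(Z-Z^*),O\Big]+\int d\kappa\,\cD_{L_\kappa}(O).
\end{equation}
The difference between $\mathcal R_1$ and $\mathcal R_0$ is removed by the second corrector
\[
K'=\int_>\int_0^yds\;\beta_{-s}\circ\mathfrak r\circ\beta_s .
\]
By \eqref{Xbound} its norm is $\lesssim\eps^2$, and
\[
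\partial_uK'(O)+\I[\tilde h,K'(O)]=K'(B)+\mathcal R_0(O)-\mathcal R_1(O).
\]
Using the first bound in \eqref{rest} we get
\[
\frac d{du}\av{K'(O)}_u=\av{\mathcal R_0(O)-\mathcal R_1(O)}_u+\Ot(\eps^5).
\]
We add this to \eqref{step1} and use \eqref{R2} and \eqref{R0}. The claim follows with $c(u)=\av{K(O)+K'(O)}_u$.
\end{proof}

\subsection{The jump operators}

\begin{lemma}\label{dipole}
Let $\vec L$ be given by \eqref{jump}. For $\norm O\le1$,
\[
\Big\langle\int d\kappa\,\cD_{L_\kappa}(O)\Big\rangle_u=\gamma\eps^3\av{\cD_{\vec L}(O)}_u+\Ot(\eps^5).
\]
\end{lemma}

\begin{proof}
By Fourier inversion and \eqref{calculus}, $\int dy\,\check F(y,\kappa)\beta_y(P)=f(\nu)P$, where $f(\lambda)=\sqrt{2\pi}\,\eps\lambda_+F(\eps\lambda\kappa)$. We thus have to put $\omega=\eps\nu$ in \eqref{G}. Since $\ddot{\vec D}=-\nu^2\vec D$ and $\dot{\vec P}_\alpha=-\I\nu\vec P_\alpha$, the function $\zeta$ drops out:
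\[
L_\kappa=\sqrt\pi\,\eps^{3/2}\hat\varphi(\eps\nu)\,\vec\eta\cdot\Big(\I\nu_+^{3/2}\vec D+\sum_{\alpha\ne0}(-\I\eps\kappa)^\alpha\nu_+^{|\alpha|+1/2}\vec P_\alpha\Big).
\]
We use the criterion \eqref{multiplier}. Replacing $\hat\varphi(\eps\nu)$ by $\hat\varphi(0)$ in the terms with $|\alpha|\le1$ costs $\Ot(\eps^{7/2})$. The terms with $|\alpha|\ge2$ add up to $\Ot(\eps^{7/2})$, because $\hat\varphi(\eps\lambda)(\eps\lambda)^{|\alpha|-2}$ and its first three derivatives with respect to $\log\lambda$ are bounded by $C^{|\alpha|}$. The terms with $|\alpha|=1$ are $\Ot(\eps^{5/2})$. Their interference with the dipole term is odd in $\kappa$ and integrates to zero. By \eqref{gamma},
\[
\int d\kappa\,\cD_{L_\kappa}(O)=\gamma\eps^3\cD_{\hat{\vec L}}(O)+\Ot(\eps^5),\qquad\hat{\vec L}=\nu_+^{3/2}\vec D .
\]

Next we replace $\tilde h$ by $\heff$ in the definition of $\nu$. Since $\nu^j\Delta=\Ot(\eps^3)$, this changes each $\nu^j\vec D$ by $\Ot(\eps^2)$, and the propagators in \eqref{calculus} by $\Ot(\eps^2)|t|$. The kernel of $\lambda_+^{3/2}/(1+\lambda^2)$ has a finite first moment, so $\hat{\vec L}$ changes by $\Ot(\eps^2)$. \emph{From now on $\nu$ and dots on operators refer to $\heff$.}

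The spectrum of $\heff$ up to $E_1$ is discrete by \eqref{bound}. As $\hat{\vec L}$ lowers the energy, $\vec L=\hat{\vec L}\Pi$. Fix $E_0<E<E_1$ and let $\Pi'=\id(\heff\le E)$. By \eqref{energy}, \eqref{gap} and $\heff-h=\Ot(\eps^2)$ we have $\Psi_u=\Pi'\Psi_u+\Ot(\eps^2)$. Applying \eqref{gap} with a double commutator gives $(1-\Pi)\hat{\vec L}^*\cdot\hat{\vec L}\,\Pi'=\Ot(\eps^2)$. These two bounds show that $\av{\cD_{\hat{\vec L}}(O)-\cD_{\vec L}(O)}_u=\Ot(\eps^2)$.
\end{proof}

\begin{proof}[Proof of theorem \ref{main}]
Let $\cL^\dagger$ be the adjoint of $\cL$, and let $O(u)=\E^{(t-\eps u)\cL^\dagger}O_0$ with $\norm{O_0}\le1$. Then $\norm{O(u)}\le1$ for $\eps u\le t$, and
\[
B=-\I[\Delta,O]-\gamma\eps^3\cD_{\vec L}(O)=\Ot(\eps^3).
\]
Proposition \ref{master} and lemma \ref{dipole} give $\frac d{du}(\av O_u+c(u))=\Ot(\eps^5)$. We integrate over $s/\eps\le u\le t/\eps$ and take the supremum over $O_0$. For the fully dressed state $\tilde\rho(\eps u)=\tr_\fock|\Psi_u\rangle\langle\Psi_u|$ this yields
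\[
\norm{\tilde\rho(t)-\E^{(t-s)\cL}\tilde\rho(s)}_1\lesssim\eps^2+\eps^4(t-s).
\]
Since $\E^{t\cL}$ is a contraction, corollary \ref{undress} implies \eqref{mainest}.

We already know that $\heff-h=\Ot(\eps^2)$. By proposition \ref{expansion}, $\heff-h_{\mathrm D}=\eps^2\Op(q')+\Ot(\eps^3)$, where $q'$ grows at most quadratically in $p$ and vanishes on $\{\hcl<E_2\}$. Let $f\in C_0^\infty((-\infty,E_2))$ equal one near $[\inf V,E_1]$. Then $\Op(q')f(h)=\Or(\eps^\infty)$, and \eqref{gap} gives $(h+\I)(1-f(h))\Pi=\Ot(\eps^2)$. Hence $(\heff-h_{\mathrm D})\Pi=\Ot(\eps^3)$.
\end{proof}

\section{Radiation damping}\label{secrad}

Since $\heff-h=\Ot(\eps^2)$, Egorov's theorem holds for $\heff$ on bounded time intervals, with the flow of $\hcl$ and the error $\Ot(\eps)$. The operators $\nu^j\vec D$ differ by $\Ot(\eps^2)$ from those defined with $h$. In particular they are uniformly bounded, without logarithms, and so are the $\nu^j\vec L$.

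\subsection{The Larmor law}\label{seclarmor}

\begin{proof}[Proof of theorem \ref{larmor}]
Let $\tau=\eps^3t$ and $\varrho(\tau)=\E^{t\cL}(\Pi\rho_0\Pi)$. By theorem \ref{main} and \eqref{gap}, $\norm{\rho(t)-\varrho(\tau)}_1\lesssim\eps$ for $\tau\le T$. It is enough to prove \eqref{balance} along a subsequence of an arbitrary sequence of values $\eps\to0$, initial states and final times. We can thus assume that the final values of $\tau$ converge, and that for all $a\in C_0^\infty(\R^{6N})$
\[
\tr(\Op(a)\varrho(\tau))\to\int a\,d\mu_\tau\qquad\text{weak-$*$ in }L^\infty(0,T).
\]
Here the $\mu_\tau$ are probability measures on $\{\hcl\le E_1\}$. The Lindblad equation gives
\[
\eps^3\frac d{d\tau}\tr(\Op(a)\varrho)=\tr(\Op(\dot a)\varrho)+o(1).
\]
Hence $\mu_\tau$ is invariant under the classical flow for almost every $\tau$.

We may assume that $f$ has compact support. By Fourier decomposition and dominated convergence it then suffices to take $F=\exp\I(b_0\hcl+\vec b\cdot\vec J)$, with $\vec b=0$ if there is no symmetry. Let $\hat F=\exp\I(b_0\heff+\vec b\cdot\Op(\vec J))$. This unitary commutes with $\heff$. Differentiating
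\[
\E^{-\I s(b_0\heff+\vec b\cdot\Op(\vec J))}\,\Op\big(\vartheta\E^{\I s(b_0\hcl+\vec b\cdot\vec J)}\big)
\]
in $s$ shows that $\hat F\,\Op(\vartheta)=\Op(\vartheta F)+\Or(\eps)$. Thus $(\hat F-\Op(\vartheta F))\Pi=o(1)$.

Conjugation by $\hat F$ is a time translation by $\eps b_0$ followed by a rotation by $\eps\vec b$. Therefore
\[
\hat F\vec L\hat F^*=\vec L+\eps\vec L'+\Or(\eps^2),\qquad\vec L'=b_0\dot{\vec L}+\vec b\times\vec L .
\]
Inserting this in $\cL^\dagger\hat F=\gamma\eps^2\cD_{\vec L}(\hat F)$ we find
\begin{equation}\label{dF}
\frac d{d\tau}\tr(\hat F\varrho)=\frac\gamma2\,\tr\big((\vec L^*\cdot\vec L'-\vec L'^*\cdot\vec L)\hat F\varrho\big)+\Or(\eps).
\end{equation}
As $\varrho=\Pi\varrho\Pi$, we can replace $\vec L$ by $\hat{\vec L}$ here. The kernels in \eqref{calculus} are integrable. Egorov's theorem and dominated convergence therefore show that the trace on the right converges weak-$*$ to
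\[
(\nu_+^{3/2}\vec d,\nu_+^{3/2}\vec d')-(\nu_+^{3/2}\vec d',\nu_+^{3/2}\vec d),\qquad\vec d'=b_0\dot{\vec d}+\vec b\times\vec d .
\]
In this formula $(\vec a_1,\vec a_2)=\int\bar{\vec a}_1\cdot\vec a_2\,F\,d\mu_\tau$, and $\nu=\I\,d/dt$ is the generator of the classical flow. It is self-adjoint on $L^2(\mu_\tau)$, commutes with multiplication by $F$, and changes sign under complex conjugation. Since $\vec d$ and $\vec d'$ are real, the limit equals
\[
\big(\vec d,(\nu_+^3-(-\nu)_+^3)\vec d'\big)=(\nu^3\vec d,\vec d')=\int\dddot{\vec d}\cdot\I\vec d'F\,d\mu_\tau .
\]
Now $\I\vec d'F=\sum_je_j\nabla_{\vec p_j}F$, so integrating \eqref{dF} proves \eqref{balance}. For $F=\hcl$ the symbol is $\dddot{\vec d}\cdot\dot{\vec d}$. It differs from $-|\ddot{\vec d}|^2$ by a time derivative, whose integral with respect to $\mu_\tau$ vanishes.
\end{proof}

\begin{proof}[Proof of corollary \ref{inspiral}]
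We first check that the vector field \eqref{averaged} is smooth up to the boundary of its domain. Write $z=r^2$ and $V=\tilde V(z)$, with $\tilde V$ smooth. Along an orbit,
\[
\ddot z=-U_E'(z),\qquad\tfrac12\dot z^2+U_E(z)=-2|\vec J|^2,\qquad U_E(z)=4z(\tilde V(z)-E).
\]
By hypothesis $U_E''=V''+3V'/r>0$. So there is a coordinate change $z=z_E(y)$, smooth in $(E,y)$, with $U_E=\min U_E+y^2/2$. Put $A^2=-4|\vec J|^2-2\min U_E$. The time average of a smooth function $a(z)$ is
\[
\int_0^{2\pi}d\phi\,a(z_E(A\cos\phi))\,z_E'(A\cos\phi)\Big/\int_0^{2\pi}d\phi\,z_E'(A\cos\phi).
\]
This is smooth and even in $A$, hence a smooth function of $(E,A^2)$. Both $V'^2$ and $V'/r$ are smooth in $z$. The vector field therefore extends to a smooth, compactly supported field $\mathcal X$ on $\R^4$.

Modulo time derivatives, the symbol in \eqref{balance} is
\[
-e_1^2\big(V'^2\,\partial_Ef+(V'/r)\,\vec J\cdot\nabla_{\vec J}f\big).
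\]
Under the invariant measure $\mu_\tau$ it can be replaced by its time average. Let $m_\tau$ be the distribution of $(\hcl,\vec J)$ under $\mu_\tau$. By \eqref{balance}, the trace in the corollary converges along the subsequence, for every $\tau$, to
\[
\int f\,dm_0+\int_0^\tau d\tau'\int\mathcal X\cdot\nabla f\,dm_{\tau'} .
\]
For almost every $\tau$ this limit also equals $\int f\,dm_\tau$. Thus $m_\tau$ solves the continuity equation for $\mathcal X$. Its unique solution is the image of $m_0$ under $\Xi_\tau$, so the limit does not depend on the subsequence.
\end{proof}

\subsection{Decay to the ground state}\label{secground}

We assume (R) and recall the harmonic approximation \cite{Si,DS}. In the variables $x=x_*+\eps^{1/2}y$, the eigenvalues of $(h-V(x_*))/\eps$ in any bounded interval converge, with multiplicities, to those of the oscillator $h_{\mathrm{osc}}$ defined by the Hessian of $V$. The spectral projections of the corresponding clusters converge in norm. The same is true for $\heff=h+o(\eps)$. In particular the lowest eigenvalue $E_{\mathrm g}=V(x_*)+\Or(\eps)$ is simple, and
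\begin{equation}\label{hgap}
\cE:=\heff-E_{\mathrm g}\ge c\,\eps\,(1-P_{\mathrm g}).
\end{equation}
On $\mathrm{Ran}\,\Pi$ a direct computation gives
\[
\cL^\dagger\cE=-\gamma\eps^3A,\qquad A=\mathrm{Re}\,(\vec L^*\cdot\nu\vec L).
\]

\begin{lemma}\label{window}
There is $\delta>0$ such that, for small $\eps$, $\av{\phi,A\phi}\ge\delta\av{\phi,\cE\phi}$ for every $\phi\in\mathrm{Ran}\,\Pi$ whose spectral support with respect to $\heff$ lies in an interval of length $2\delta\eps$.
\end{lemma}

\begin{proof}
Otherwise there are sequences $\eps,\delta\to0$ and unit vectors $\phi$ which violate the inequality. Put $\xi=\av{\phi,\cE\phi}$ and $\hat\nu=(\xi-\cE)/\eps$. By \eqref{hgap}, $\xi\ge c\eps$. On the spectral window of $\phi$ we have $|\hat\nu|\le2\delta$.

The principal symbols of the $\nu^j\dot{\vec D}$ vanish at the nondegenerate minimum $(x_*,0)$ of $\hcl$. By the G\aa rding inequality, these operators are $\Or(\xi^{1/2})$ on the window. For $P=\nu^j\dot{\vec D}$ we have $\hat\nu P\phi=(\nu P)\phi+P\hat\nu\phi$. Also $\E^{-\I t\heff/\eps}\phi$ is equal to $\E^{-\I t(E_{\mathrm g}+\xi)/\eps}\phi$ up to a vector in the window of norm at most $\min(2,2\delta|t|)$. Hence \eqref{calculus} gives
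\[
f(\nu)\dot{\vec D}\,\phi=f(\hat\nu)\dot{\vec D}\,\phi+o(\xi^{1/2})
\]
for $f=\lambda,\ \lambda_+^{1/2},\ \lambda_+^{3/2}$ and $\E^{-\I\lambda t}$.

Let $m$ be the spectral measure of $\hat\nu$ in the vector $\xi^{-1/2}\dot{\vec D}\phi$, summed over the three components. All its moments are bounded, so we can assume that it converges, with all moments, to a measure $m_\infty$. Since $\vec L\phi=\I\nu_+^{1/2}\dot{\vec D}\phi$, we have $\av{\phi,A\phi}=\xi(\int\lambda_+^2dm+o(1))$. Our assumption implies
\begin{equation}\label{noemission}
\int\lambda_+^2\,dm_\infty=0 .
\end{equation}
Passing to a subsequence, there are two cases.

\emph{Case 1: $\xi/\eps\to\infty$.} The Fourier transform of $m$ is
\[
\xi^{-1}\av{\phi,\dot{\vec D}\cdot\E^{\I t\heff/\eps}\dot{\vec D}\,\E^{-\I t\heff/\eps}\phi}+o(1).
\]
Its imaginary part is given by a commutator. By Egorov's theorem, for $h$ and for its perturbation $\tilde h\in h+\eps^2\mathcal P$, and by $\Delta=\Ot(\eps^3)$, the evolved operator differs from the one evolved with $h$ by $\Ot(\eps^2)$. The commutator is therefore $\Or(\eps)=o(\xi)$. So $m_\infty$ is even, and \eqref{noemission} gives $\int\lambda^2dm_\infty=0$. It follows that
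\begin{equation}\label{small}
\norm{\ddot{\vec D}\,\E^{-\I t\heff/\eps}\phi}^2=o(\xi),\qquad\text{locally uniformly in }t.
\end{equation}
On the other hand, (R) implies that for some $T,c>0$
\[
\int_{-T}^Tdt\,|\ddot{\vec d}(t)|^2\ge c\,(\hcl-V(x_*))
\]
in a neighborhood of $\{\hcl\le E_1\}$. Near the equilibrium this holds because the Hessian of the left side is positive definite, and elsewhere by compactness. By Egorov's theorem in the form just used and the G\aa rding inequality, the integral of the left side of \eqref{small} over $[-T,T]$ is at least $c\xi-C\eps$. This is a contradiction.

\emph{Case 2: $\xi/\eps$ is bounded.} In the variables $y$, a subsequence of the $\phi$ converges to a normalized excited eigenvector $\phi_\infty$ of $h_{\mathrm{osc}}$. The bounded sequence $\eps^{-1/2}\dot{\vec D}\phi$ converges weakly to $-\I\sum_je_j\nabla_{\vec y_j}\phi_\infty$. By \eqref{noemission} this vector has no component in the eigenspaces of lower energy.

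Let $c_a\in\R^{3N}$ be the gradient of $d_a$. We conclude that, for each normal frequency, $\phi_\infty$ is annihilated by the lowering operators associated with the projections of $c_1,c_2,c_3$ on the modes of that frequency. These projections span the modes, since a mode orthogonal to them would have $\ddot{\vec d}\equiv0$, contrary to (R). Thus $\phi_\infty$ is the ground state, again a contradiction.
\end{proof}

\begin{proof}[Proof of theorem \ref{ground}]
We work on $\mathrm{Ran}\,\Pi$. Let $\chi\in C_0^\infty((-1,1))$ be real with $\int\chi^2=1$, and put $\chi_E=(\delta\eps)^{-1/2}\chi((\heff-E)/\delta\eps)$. By lemma \ref{window},
\[
\bar A:=\int dE\,\chi_EA\chi_E\ge\delta\,\cE .
\]
Moreover $\bar A=f(\nu)A$, where $f(\lambda)=\int dy\,\chi(y)\chi(y+\lambda/\delta)$ is smooth, compactly supported and equal to one at zero. The self-adjoint operator
\[
A_1=-\int dt\,\hat f(t)\int_0^tds\,\E^{\I s\heff/\eps}A\,\E^{-\I s\heff/\eps}
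\]
is uniformly bounded and satisfies $\dot A_1=A-\bar A$. Therefore
\[
\cL^\dagger(\cE+\gamma\eps^3A_1)=-\gamma\eps^3\bar A+\gamma^2\eps^5\cD_{\vec L}(A_1).
\]
Since $\vec LP_{\mathrm g}=0$, both $A_1$ and $\cD_{\vec L}(A_1)$ annihilate the ground state. By \eqref{hgap} they are bounded above and below by $\pm C\cE/\eps$. For small $\eps$ the operator $\cE'=\cE+\gamma\eps^3A_1$ thus lies between $\cE/2$ and $2\cE$, and $\cL^\dagger\cE'\le-c\,\eps^3\cE'$. Using \eqref{hgap} once more we obtain, for every state $\varrho$ on $\mathrm{Ran}\,\Pi$,
\begin{equation}\label{mixing}
\norm{\E^{t\cL}\varrho-P_{\mathrm g}}_1\le2\big(\tr((1-P_{\mathrm g})\E^{t\cL}\varrho)\big)^{1/2}\le C\eps^{-1/2}\E^{-c\eps^3t/2}.
\end{equation}

Choose $C_0$ so that the right side is $\Or(\eps)$ at $t_0=C_0\eps^{-3}|\log\eps|$. For $t\le t_0$ the first claim is contained in theorem \ref{main}. Let $t\ge t_0$. By corollary \ref{undress} and \eqref{gap}, both $\rho_0$ and $\rho(t-t_0)$ are within $\Ot(\eps)$ of states on $\mathrm{Ran}\,\Pi$. Hence \eqref{mixing} and \eqref{mainest} give
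\[
\E^{t\cL}\rho_0=P_{\mathrm g}+\Ot(\eps),\qquad\rho(t)=\E^{t_0\cL}\rho(t-t_0)+\Ot(\eps)=P_{\mathrm g}+\Ot(\eps)
\]
in trace norm. This proves both claims.
\end{proof}

\begin{thebibliography}{KFW}

\bibitem[CM]{CM} E. C\'ardenas, D. Mitrouskas, Radiative corrections to the dynamics of a tracer particle coupled to a Bose scalar field, arXiv:2405.05251.

\bibitem[Da]{Da} E. B. Davies, Markovian master equations, Commun. Math. Phys. 39 (1974), 91--110.

\bibitem[Dav]{Dav} D. Davidovi\'c, Completely positive, simple, and possibly highly accurate approximation of the Redfield equation, Quantum 4 (2020), 326.

\bibitem[DK]{DK} W. De Roeck, A. Kupiainen, Approach to ground state and time-independent photon bound for massless spin-boson models, Ann. Henri Poincar\'e 14 (2013), 253--311.

\bibitem[DS]{DS} M. Dimassi, J. Sj\"ostrand, \emph{Spectral Asymptotics in the Semi-Classical Limit}, Cambridge University Press, 1999.

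\bibitem[JL]{JL} L. Jougla, N. Leopold, Classical limit of the Pauli--Fierz dynamics, arXiv:2605.00228.

\bibitem[KFW]{KFW} G. Kir\v sanskas, M. Francki\'e, A. Wacker, Phenomenological position and energy resolving Lindblad approach to quantum kinetics, Phys. Rev. B 97 (2018), 035432.

\bibitem[KS]{KS} M. Kunze, H. Spohn, Post-Coulombian dynamics at order $c^{-3}$, J. Nonlinear Sci. 11 (2001), 321--396.

\bibitem[LL]{LL} L. D. Landau, E. M. Lifshitz, \emph{The Classical Theory of Fields}, 4th ed., Pergamon, 1975.

\bibitem[Me]{Me} M. Merkli, Quantum Markovian master equations: resonance theory shows validity for all time scales, Ann. Phys. 412 (2020), 167996.

\bibitem[NR]{NR} F. Nathan, M. S. Rudner, Universal Lindblad equation for open quantum systems, Phys. Rev. B 102 (2020), 115109.

\bibitem[PSV]{PSV} G. C. Papanicolaou, D. Stroock, S. R. S. Varadhan, Martingale approach to some limit theorems, Duke Univ. Math. Ser. III, 1977.

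\bibitem[RS]{RS} M. Reed, B. Simon, \emph{Methods of Modern Mathematical Physics II}, Academic Press, 1975.

\bibitem[Si]{Si} B. Simon, Semiclassical analysis of low lying eigenvalues I, Ann. Inst. H. Poincar\'e A 38 (1983), 295--308.

\bibitem[Sp]{Sp} H. Spohn, \emph{Dynamics of Charged Particles and Their Radiation Field}, Cambridge University Press, 2004.

\bibitem[Ten]{Ten} L. Tenuta, Quasi-static limits in nonrelativistic quantum electrodynamics, Ann. Henri Poincar\'e 9 (2008), 553--593.

\bibitem[Teu]{Teu} S. Teufel, Effective $N$-body dynamics for the massless Nelson model and adiabatic decoupling without spectral gap, Ann. Henri Poincar\'e 3 (2002), 939--965.

\bibitem[TT]{TT} L. Tenuta, S. Teufel, Effective dynamics for particles coupled to a quantized scalar field, Commun. Math. Phys. 280 (2008), 751--805.

\bibitem[TW]{TW} S. Teufel, J. Wachsmuth, Spontaneous decay of resonant energy levels for molecules with moving nuclei, Commun. Math. Phys. 315 (2012), 699--738.

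\bibitem[Zw]{Zw} M. Zworski, \emph{Semiclassical Analysis}, American Mathematical Society, 2012.

\end{thebibliography}

\end{document}
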